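# NO P-POINTS WITH A LARGE DOMINATING NUMBER

Claude

*Autonomous unpublished manuscript*

Abstract. We prove that the non-existence of P-points is consistent with $\mathfrak d>\omega_1$. In our models $\operatorname{add}(\mathcal M)=\operatorname{cof}(\mathcal M)$ can be arbitrarily large, and all new reals are added by a ccc forcing. In particular, it is consistent that $\mathfrak b=\mathfrak d=\omega_2$, $\mathfrak c=\omega_3$ and there are no P-points.

2020 *Mathematics Subject Classification.* Primary 03E35; Secondary 03E17, 54D80.

## 1. Introduction

We begin with two classical notions. A non-principal ultrafilter $\mathcal U$ on $\omega$ is a *P-point* if

$$\forall\,(E_l)_{l\in\omega}\in\mathcal U^\omega\ \exists\,X\in\mathcal U\ \forall\,l\colon X\subseteq^*E_l,$$

and a *Q-point* if it contains a selector for every partition of $\omega$ into finite sets.

The existence of both is tied to the dominating number $\mathfrak d$. There are P-points if $\mathfrak d=\mathfrak c$ (see [Ket76]). There are Q-points if $\operatorname{cov}(\mathcal M)=\mathfrak d$ (see [Can90]), hence if $\mathfrak d=\omega_1$. On the other hand, Shelah constructed a model without P-points (see [Wim82]), and Miller [Mil80] showed that the Laver model has no Q-points. This leaves a well-known problem (see [HvM90]):

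**Question A.** *Is it consistent that there are neither P-points nor Q-points?*

Such a model has to satisfy $\omega_1<\mathfrak d<\mathfrak c$. Chodounský and Guzmán [CG19] obtained models without P-points in which $\mathfrak c$ is arbitrarily large, using products of Silver forcing (see [CGV26] for a recent simpler proof). However, to the best of our knowledge, all previous models without P-points satisfy $\mathfrak d=\omega_1$. So already the following part of the problem has been open:

**Question B.** *Is it consistent that $\mathfrak d>\omega_1$ and there are no P-points?*

The two standard kinds of iteration do not help. The usual countable support iterations give $\mathfrak c\le\omega_2$, and then $\mathfrak d>\omega_1$ means $\mathfrak d=\mathfrak c$. Finite support iterations of non-trivial ccc forcing notions produce P-points when their length has uncountable cofinality (see [Roi78]).

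We answer Question B positively. We do not settle Question A, as our models contain Q-points.

Our proof has some resemblance to the method by which Farkas, Klausner and Lischka [FKL23, Section 4] proved the consistency of $\operatorname{cof}(\mathcal M)<\mathfrak s_{1/2}$. They rewrite a generic set on a late block, as a copy of a given set or of its complement, with blocks long enough to absorb the error. They also show that the resulting blockwise genericity survives Hechler forcing, so that a short dominating family can be put on top of many generic sets. We express the freedom to make late changes as a continuous group action and prove that a Hechler-like forcing preserves it. The main point is that, after this forcing, infinitely many changes can be made at once without losing genericity. This allows us to replace a linear iteration by repeated amalgamation.

Two ingredients are borrowed. Parity sets, and their use together with $\Delta$-systems against P-points, come from [CG19]. Adding a ccc forcing by a preparatory forcing is a known technique, see e. g. [GKSW14].

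In section 2, we introduce continuous actions and sparse sets and prove the preservation lemma.

In section 3, we define the preparatory forcing and prove two amalgamation lemmas.

In section 4, we answer Question B by constructing models without P-points in which $\operatorname{add}(\mathcal M)=\operatorname{cof}(\mathcal M)$ is large (Theorem 4.3).

In section 5, we compute the bisecting numbers and the rest of Cichoń's diagram in these models.

## 2. Continuous Actions and Sparse Sets

For a set $I$, let $\Gamma(I)$ be the group $([I]^{<\omega},\triangle)$, and let $\Gamma_j(I)=[I]^{\le j}$. Each $\Gamma_j(I)$ is a compact subset of $2^I$.

Suppose that $\Gamma(I)$ acts by automorphisms on a complete Boolean algebra $\mathbb B$. If $G\subseteq\mathbb B$ is a generic ultrafilter, then so is $\sigma G$ for every $\sigma\in\Gamma(I)$, and $V[\sigma G]=V[G]$. As usual, statements about all generic filters abbreviate forcing statements.

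**Definition 2.1.** The action is *continuous* if for every generic $G$, every $b\in G$ and every $j\in\omega$ there is a finite $F\subseteq I$ such that $b\in\sigma G$ for all $\sigma\in\Gamma_j(I\setminus F)$.

It suffices to check this for $b$ from a dense set. Continuity is inherited by invariant complete subalgebras and by the subgroups $\Gamma(I')$ with $I'\subseteq I$.

**Lemma 2.2.** *Let the action be continuous, let $\dot a$ be a name for an element of $V$, let $G$ be generic and let $j\in\omega$. Then there is a finite $F\subseteq I$ such that for $\sigma\in\Gamma_j(I)$ the value $\dot a^{\sigma G}$ depends only on $\sigma\cap F$.*

*Proof.* Work in $V[G]$. Given $\sigma_0\in\Gamma_j(I)$, let $v=\dot a^{\sigma_0G}$. Applying continuity to $\sigma_0G$ and $[\![\dot a=\check v]\!]$ yields a finite set $F'$. If $\sigma\in\Gamma_j(I)$ and $\sigma\cap(F'\cup\sigma_0)=\sigma_0$, then $\sigma\triangle\sigma_0\in\Gamma_j(I\setminus F')$, so $\dot a^{\sigma G}=v$. Thus $\sigma\mapsto\dot a^{\sigma G}$ is locally constant on the compact set $\Gamma_j(I)$, and therefore depends on finitely many coordinates. $\square$

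**Definition 2.3.** A *frame* in $I$ is a sequence $\bar F=(F_j)_{j\in\omega}$ of finite subsets of $I$ with $F_j\subseteq F_{j+1}$. A set $s\subseteq I$ *obeys $\bar F$ from $m$ on* if $|s\cap F_j|\le j$ for all $j\ge m$. If $m=0$, we say that $s$ *obeys* $\bar F$; in this case $s\cap F_0=\varnothing$. The set $s$ is *sparse* over a model $W$ if it obeys every frame in $W$ from some point on.

The following is immediate from the definition.

**Fact 2.4.**

(1) If $s$ and $s'$ obey $(F_{2j+1})_{j\in\omega}$ from $m$ on, then $s\cup s'$ obeys $\bar F$ from $2m$ on. Hence the sparse sets are closed under subsets and finite unions.

(2) If $t\in[\omega]^\omega$ is sparse over $W$, then its increasing enumeration dominates $\omega^\omega\cap W$.

We now extend a continuous action from finite sets to sparse sets. Let $\dot a$ be a name for an element of $V$. A frame $\bar F\in V[G]$ *guides* $\dot a$ if, for every $j$, the value $\dot a^{\sigma G}$ for $\sigma\in\Gamma_{j+1}(I)$ depends only on $\sigma\cap F_j$. Guides exist by Lemma 2.2, and every frame which is termwise larger than a guide is a guide. We identify $b\in\mathbb B$ with the name for the truth value of "$b\in\dot G$".

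**Lemma 2.5.** *Let the action be continuous, let $G$ be generic, and let $s\subseteq I$, in an extension of $V[G]$, be sparse over $V[G]$. Then there is a $V$-generic ultrafilter $sG\subseteq\mathbb B$ such that*

$$\dot a^{sG}=\dot a^{(s\cap F_m)G}$$

*whenever $\bar F$ guides $\dot a$ and $s$ obeys $\bar F$ from $m$ on. In particular, if $b\in G$ and $s$ obeys a guide for $b$, then $b\in sG$.*

*Proof.* Let $\bar F$ guide $\dot a$ and let $s$ obey $\bar F$ from $m$ on. For $j\ge m$, the sets $s\cap F_j$ and $s\cap F_{j+1}$ belong to $\Gamma_{j+1}(I)$ and have the same trace on $F_j$. So $\dot a^{(s\cap F_j)G}$ has the same value for all $j\ge m$; call it $\dot a(s)$.

This value does not depend on the guide. Indeed, if $\bar F'\in V[G]$ is termwise larger than $\bar F$, then for large $j$ the sets $s\cap F_j$ and $s\cap F'_j$ belong to $\Gamma_j(I)$ and have the same trace on $F_j$.

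Let $sG=\{b\in\mathbb B\mid b(s)=\text{true}\}$. Any finitely many elements of $\mathbb B$ have a common guide $\bar F$, and on these elements $sG$ agrees with $(s\cap F_j)G$ for large $j$. Hence $sG$ is an ultrafilter.

A guide for $\dot a$ also guides every $[\![\dot a=\check v]\!]$, so this Boolean value belongs to $sG$ for $v=\dot a(s)$. Applying this to the name for the generic member of a maximal antichain shows that $sG$ meets the antichain. So $sG$ is $V$-generic, and $\dot a^{sG}=\dot a(s)$. $\square$

Next we add sparse sets. For $\nu\in\Gamma(J)$ and a frame $\bar F$ in $J$, put

$$[\nu,\bar F]=\{\nu'\in\Gamma(J)\mid\nu\triangle\nu'\text{ obeys }\bar F\}.$$

Let $\mathbb S(J)$ consist of all pairs $(\nu,\bar F)$, with $(\nu',\bar F')\le(\nu,\bar F)$ iff $[\nu',\bar F']\subseteq[\nu,\bar F]$. Enlarging the frame strengthens a condition. Moreover,

$$(*)\qquad\text{if }\nu'\in[\nu,\bar F],\ r=|\nu\triangle\nu'|\text{ and }F'_j\supseteq F_{j+r}\text{ for all }j,\text{ then }(\nu',\bar F')\le(\nu,\bar F).$$

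To see this, let $\nu''\in[\nu',\bar F']$. Then $\nu''$ agrees with $\nu'$ on $F_r$, and for $j>r$ we have $|(\nu\triangle\nu'')\cap F_j|\le r+(j-r)$.

By $(*)$, two conditions are compatible iff the corresponding subsets of $\Gamma(J)$ intersect. For a generic filter $H\subseteq\mathbb S(J)$, let

$$s_H=\bigcup\{\nu\cap F_0\mid(\nu,\bar F)\in H\}.$$

Then $s_H\cap F_0=\nu\cap F_0$ whenever $(\nu,\bar F)\in H$.

Part (1) of the next lemma is an instance of Tkachenko's theorem that $\sigma$-compact groups are ccc (see [Tka83]). We include a direct argument.

**Lemma 2.6.** *Let $H\subseteq\mathbb S(J)$ be generic.*

(1) *$\mathbb S(J)$ is ccc.*

(2) *If $(\nu,\bar F)\in H$, then $s_H\triangle\nu$ obeys $\bar F$. In particular, $(\varnothing,\bar F)$ forces that $s_H$ obeys $\bar F$.*

(3) *$s_H$ is sparse over $V$.*

(4) *If $J=\omega$, then $s_H$ is infinite, and the parities of its elements, listed in increasing order, form a Cohen real over $V$.*

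*Proof.* (1): Take uncountably many conditions $(\nu_\zeta,\bar F^\zeta)$. We may assume that all $\nu_\zeta$ have the same size $m$, that the sets $\nu_\zeta\cup F^\zeta_m$ form a $\Delta$-system with root $R$, and that $\nu_\zeta\cap R$ is constant. For $\zeta\ne\eta$, the set $\nu_\eta\setminus\nu_\zeta$ has at most $m$ elements and misses $F^\zeta_m$, so it obeys $\bar F^\zeta$. By symmetry, $\nu_\zeta\cup\nu_\eta\in[\nu_\zeta,\bar F^\zeta]\cap[\nu_\eta,\bar F^\eta]$.

(2): Given $j$, choose $(\nu',\bar F')\in H$ below $(\nu,\bar F)$ with $F'_0\supseteq F_j$. Then $s_H$ agrees with $\nu'$ on $F_j$, and $\nu'\in[\nu,\bar F]$.

(3): Given a frame $\bar F\in V$, by density there is $(\nu,\bar F')\in H$ with $F'_j\supseteq F_{j+|\nu|}$ for all $j$. By (2), $s_H$ obeys $\bar F$ from $|\nu|$ on.

(4): Let $(\nu,\bar F)$ be a condition and $w\in2^r$ with $r>0$. Choose a set $\sigma$ of $r$ integers above $\nu\cup F_r$ whose parities are given by $w$. Then $\nu\cup\sigma\in[\nu,\bar F]$. By $(*)$, some extension of $(\nu,\bar F)$ forces that $\nu\cup\sigma$ is an initial segment of $s_H$. $\square$

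The following preservation lemma is our counterpart of [FKL23, Lemma 4.6].

**Lemma 2.7.** *Let $\Gamma(I)$ act continuously on $\mathbb B$, let $J$ be disjoint from $I$, and let $\mathbb C$ be the completion of $\mathbb B*\dot{\mathbb S}(J)$. Then $\Gamma(I\cup J)$ acts continuously on $\mathbb C$ in such a way that, for $\sigma\in\Gamma(I)$ and $\tau\in\Gamma(J)$, the element $\sigma\cup\tau$ changes the generic pair $(G,s_H)$ to $(\sigma G,s_H\triangle\tau)$.*

*Proof.* The triples $(b,\nu,\dot F)$, where $b\ne0$, $\nu\in\Gamma(J)$ and $\dot F$ is a name for a frame, form a dense set. Define the action on them by

$$(b,\nu,\dot F)\longmapsto(\sigma b,\nu\triangle\tau,\sigma\dot F).$$

These maps preserve the order, so they extend to automorphisms of $\mathbb C$, and they have the stated effect on $(G,s_H)$. The triple $(b,\nu,\dot F)$ belongs to the image of $G*H$ iff $b\in\sigma G$ and $(\nu\triangle\tau,\dot F^{\sigma G})\in H$.

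To prove continuity, fix $(b,\nu,\dot F)\in G*H$ and $m\in\omega$, and write $\bar F=\dot F^G$. By Lemma 2.2, the sets

$$F^*_j=\bigcup\{\dot F_j^{\sigma G}\mid\sigma\in\Gamma_m(I)\}$$

are finite, so they form a frame in $V[G]$. By density there is $(\nu',\bar F')\in H$ below $(\nu,\bar F)$ such that $F'_j\supseteq F^*_{j+r}$ for all $j$, where $r=|\nu\triangle\nu'|+m$. By the continuity of the action on $\mathbb B$, there is a finite $E\subseteq I$ such that every $\sigma\in\Gamma_m(I\setminus E)$ satisfies

$$b\in\sigma G\qquad\text{and}\qquad\dot F_j^{\sigma G}=F_j\text{ for all }j\le r.$$

Let $\sigma\in\Gamma_m(I\setminus E)$ and $\tau\in\Gamma_m(J\setminus F_r)$. It remains to show that $(\nu',\bar F')\le(\nu\triangle\tau,\dot F^{\sigma G})$. Take $\nu''\in[\nu',\bar F']$ and put $\rho=\nu''\triangle\nu\triangle\tau$.

If $j\le r$, then both $\tau$ and $\nu'\triangle\nu''$ miss $\dot F_j^{\sigma G}=F_j$. Hence $|\rho\cap\dot F_j^{\sigma G}|=|(\nu\triangle\nu')\cap F_j|\le j$.

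If $j>r$, then $\dot F_j^{\sigma G}\subseteq F'_{j-r}$, and so

$$|\rho\cap\dot F_j^{\sigma G}|\le|\nu\triangle\nu'|+|\tau|+|(\nu'\triangle\nu'')\cap F'_{j-r}|\le r+(j-r)=j.\qquad\square$$

## 3. Amalgamating Systems

From now on, $\lambda$ is a regular uncountable cardinal such that $\lambda^{<\lambda}=\lambda$ and $\mu^\omega<\lambda$ for all $\mu<\lambda$. In particular $\lambda\ge\omega_2$. We also fix a cardinal $\kappa>\lambda$ with $\kappa^\omega=\kappa$. For $x\subseteq\kappa\times\omega$ we write $x_\alpha=\{n\mid(\alpha,n)\in x\}$.

**Definition 3.1.** A *system* is a triple $p=(S,\mathbb B,\dot x)=(S_p,\mathbb B_p,\dot x^p)$, where $S\in[\kappa]^{<\lambda}$, $\mathbb B$ is a ccc complete Boolean algebra and $\dot x$ is a $\mathbb B$-name for a subset of $S\times\omega$, such that

(a) the values $[\![i\in\dot x]\!]$ for $i\in S\times\omega$ completely generate $\mathbb B$, and

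(b) there is a continuous action of $\Gamma(S\times\omega)$ on $\mathbb B$ with $\dot x^{\sigma G}=\dot x^G\triangle\sigma$.

Let $q\le p$ if $S_q\supseteq S_p$ and there is a complete embedding $\mathbb B_p\to\mathbb B_q$ sending each $[\![i\in\dot x^p]\!]$ to $[\![i\in\dot x^q]\!]$. We denote this forcing notion by $\mathbb Q$.

By (a) and the ccc, $|\mathbb B|\le(|S|+\omega)^\omega<\lambda$. So, up to isomorphism, $\mathbb Q$ is a set.

Also by (a), the actions and the embeddings are unique. If $q\le p$, we regard $\mathbb B_p$ as a complete subalgebra of $\mathbb B_q$. Then $\sigma\in\Gamma(S_q\times\omega)$ acts on $\mathbb B_p$ as $\sigma\cap(S_p\times\omega)$ does, since this is true on the generators.

If a triple satisfies all requirements except (a), then the complete subalgebra generated by the values $[\![i\in\dot x]\!]$ is invariant. Passing to it, we obtain a system, which we call the *induced* system.

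In any system the sets $x_\alpha$ are forced to be infinite and pairwise distinct. Indeed, by continuity, a true statement of the form $x_\alpha=a$ with $a$ finite, or $x_\alpha=x_\beta$ with $\alpha\neq\beta$, would remain true after changing one late bit of $x_\alpha$.

**Lemma 3.2.** *The following statements hold:*

(1) *If $p\in\mathbb Q$ and $\alpha\in\kappa\setminus S_p$, then there is a $q\le p$ with $\alpha\in S_q$ such that $\mathbb B_q$ forces: "$x_\alpha$ is sparse over $V[G\cap\mathbb B_p]$, and the parities of its elements form a Cohen real over this model".*

(2) *The intersection of fewer than $\lambda$ dense open subsets of $\mathbb Q$ is dense.*

*Proof.* (1): Apply Lemmas 2.6 and 2.7 with $J=\{\alpha\}\times\omega$ and take the induced system.

(2): Build a decreasing sequence $(p_i)$ which enters the dense sets one at a time. At a limit stage $\delta<\lambda$, let $S_{p_\delta}=\bigcup_{i<\delta}S_{p_i}$, and let $\mathbb B_{p_\delta}$ be the completion of $\bigcup_{i<\delta}\mathbb B_{p_i}$, with the inherited generators. Each $\mathbb B_{p_i}$ is a complete subalgebra of it.

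The theorem of Solovay and Tennenbaum says that the union of a well-ordered chain of ccc complete algebras under complete embeddings is ccc, provided direct limits are taken at all limit stages (see [Jec03, Chapter 16]). So $\mathbb B_{p_\delta}$ is ccc. The actions cohere and extend to the completion. The resulting action is continuous because the union is dense. Thus $p_\delta$ is a system. $\square$

**Definition 3.3.** Systems $p_k=(S_k,\mathbb B_k,\dot x^k)$, indexed by $k<2$ or by $k<\omega$, are *twins with root $R$* if

(a) $S_k\cap S_{k'}=R$ for $k\ne k'$, and

(b) there are bijections $\pi_k\colon S_0\to S_k$ fixing $R$ pointwise and isomorphisms $\mathbb B_0\to\mathbb B_k$, also denoted by $\pi_k$, which send $[\![(\alpha,n)\in\dot x^0]\!]$ to $[\![(\pi_k(\alpha),n)\in\dot x^k]\!]$.

We take $\pi_0$ to be the identity.

**Fact 3.4.** Suppose we are given $\lambda^+$ many systems $p$, each marked with an element of $\mathbb B_p$ and possibly with an element of $S_p^\omega$. Then there are a set $R$ and $\lambda^+$ many of the systems, any countably many of which are twins with root $R$, via maps preserving the marks.

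*Proof.* As $\lambda^{<\lambda}=\lambda$, we may assume that the sets $S_p$ form a $\Delta$-system with root $R$. A marked system, with constants for the elements of $R$, is a structure of size less than $\lambda$ in a fixed language of size less than $\lambda$. There are at most $2^{<\lambda}=\lambda$ isomorphism types of such structures. $\square$

Fix the partition of $\omega$ into consecutive intervals $K_l$ with $|K_l|=3l+1$, and write $K_{\le l}=K_0\cup\dots\cup K_l$. The first amalgamation lemma makes most of infinitely many isomorphic conditions true at the same time.

**Lemma 3.5.** *Let $(p_k)_{k\in\omega}$ be twins and let $0\ne b\in\mathbb B_0$. Then there are a common extension $q$ of all $p_k$ and a non-zero $c\in\mathbb B_q$ such that*

$$c\Vdash\text{“}\,|\{k\in K_l\mid\pi_k(b)\notin\dot G\}|\le l\text{ for every }l\,\text{”}.$$

*In particular, $c\le b$.*

*Proof.* Write $p_0=(S,\mathbb B,\dot x)$, let $R$ be the root, and put $I=S\times\omega$ and $N=(S\setminus R)\times\omega$. Let $J=\omega\times N$, regarded as disjoint from $I$. Let $\mathbb C$ be the completion of $\mathbb B*\dot{\mathbb S}(J)$, which is ccc, and denote the generic pair by $(G,s)$.

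The sections $s^k=\{i\in N\mid(k,i)\in s\}$ are sparse over $V[G]$. By Lemma 2.5, each $s^kG$ is $V$-generic. Since the constant frame $\{i\}$ guides $[\![i\in\dot x]\!]$, we have $\dot x^{s^kG}=\dot x^G\triangle s^k$. Define $y\subseteq\bigcup_kS_k\times\omega$ by

$$y_{\pi_k(\alpha)}=(\dot x^G\triangle s^k)_\alpha\qquad(\alpha\in S,\ k\in\omega).$$

For $\alpha\in R$ the right-hand side does not depend on $k$, so $y$ is well defined.

Identify $\bigcup_kS_k\times\omega$ with $(R\times\omega)\cup J$ by sending $(\pi_k(\alpha),n)$ to $(k,(\alpha,n))$ for $\alpha\notin R$. The action from Lemma 2.7, restricted to this index set, satisfies Definition 3.1 (b) for $\dot y$. Let $q$ be the induced system.

The map $e_k(a)=[\![a\in\dot s^k\dot G]\!]$ is a complete homomorphism from $\mathbb B$ to $\mathbb C$. It sends $[\![(\alpha,n)\in\dot x]\!]$ to $[\![(\pi_k(\alpha),n)\in\dot y]\!]$, so its range lies in $\mathbb B_q$. It is also injective. Given $a\ne0$, take $G\ni a$, and use Lemma 2.6 (2) to force that $s^k$ obeys a guide for $a$; then $a\in s^kG$. Hence $e_k\circ\pi_k^{-1}$ witnesses $q\le p_k$.

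Now let $b\in G$ and let $\bar F$ guide $b$. Force that $s$ obeys the frame

$$\big(K_{\le j}\times(F_j\cap N)\big)_{j\in\omega}.$$

If $k\in K_l$, then $s^k$ obeys $\bar F$ from $l$ on, so $b\in s^kG$ iff $b\in(s^k\cap F_l)G$. Moreover, $s^k\cap F_l=\varnothing$ for all but at most $l$ many $k\in K_l$. Thus the statement displayed in the lemma has a non-zero Boolean value $c$, which belongs to $\mathbb B_q$. Finally, $K_0=\{0\}$ gives $c\le b$. $\square$

For the second lemma we need some notation. For $a\subseteq\omega$ and $e\in2$, let

$$D^e(a)=\{n\mid|a\cap(n+1)|\equiv e\pmod 2\}.$$

So $D^0(a)$ and $D^1(a)$ partition $\omega$, and changing one bit of $a$ exchanges them from that point on.

Let $x$ be the generic set of a system with index set $S$, let $\bar\gamma=(\gamma_k)_{k\in\omega}$ be an injective sequence in $S$, and let $\xi\in S$. Let $d_\xi$ be the increasing enumeration of $x_\xi$, and define

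$$E_l(\bar\gamma,e)=\big\{n\ \big|\ |\{k\in K_l\mid n\notin D^e(x_{\gamma_k})\}|\le l\big\},$$

$$X(\bar\gamma,e,\xi)=\bigcap_{l\in\omega}\big(E_l(\bar\gamma,e)\cup d_\xi(l)\big).$$

**Lemma 3.6.** *Let $p_0,p_1$ be twins with root $R$, let $\xi\in R$ and $e\in2$, let $\bar\gamma$ be an injective sequence in $S_0\setminus R$, and let $0\ne b\in\mathbb B_0$. Then there is a $q\le p_0,p_1$ such that $b\wedge\pi_1(b)\ne0$ in $\mathbb B_q$ and*

$$\Vdash_{\mathbb B_q}\text{“}X(\bar\gamma,e,\xi)\cap X(\pi_1\circ\bar\gamma,e,\xi)\text{ is finite”}.$$

*Proof.* Let $S$, $\mathbb B$, $\dot x$, $I$ and $N$ be as in the previous proof, and let $J=2\times N$. Let $\mathbb C$ be the completion of the ccc iteration

$$\mathbb B*\dot{\mathbb S}(\omega)*\dot{\mathbb S}(J).$$

Denote the generic objects by $G$, $t=\{t_0<t_1<\cdots\}$ and $s$, and let $s^0,s^1\subseteq N$ be the sections of $s$. Note that $s$ is sparse over $V[G][t]$. Put

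$$\theta=\{(\gamma_k,t_l)\mid l\in\omega,\ k\in K_l\},\qquad u^0=s^0,\qquad u^1=s^1\triangle\theta.$$

We first check that $\theta$ is sparse over $V[G]$. Given a frame $\bar F\in V[G]$ in $I$, choose an increasing $h\in\omega^\omega\cap V[G]$ with $F_{\max K_l}\subseteq S\times h(l)$ for all $l$. Suppose that $t$ obeys the frame $(h(l))_{l\in\omega}$ from $m$ on, that is, $t_l\ge h(l)$ for $l\ge m$. If $l\ge m$ and $j\in K_l$, then only indices $k<\min K_l$ contribute to $\theta\cap F_j$, and so

$$|\theta\cap F_j|\le\min K_l\le j.$$

Hence $\theta$ obeys $\bar F$ from $\min K_m$ on. This proves sparseness. The case $m=0$ also shows that some condition of $\mathbb S(\omega)$ forces $\theta$ to obey $\bar F$.

By Fact 2.4, $u^0$ and $u^1$ are sparse over $V[G]$. Define $y\subseteq(S_0\cup S_1)\times\omega$ by

$$y_{\pi_i(\alpha)}=(\dot x^{u^iG})_\alpha=(\dot x^G\triangle u^i)_\alpha\qquad(\alpha\in S,\ i<2).$$

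Apply Lemma 2.7 twice and restrict the action to $\Gamma((R\times\omega)\cup J)$. This subgroup fixes $t$ and hence $\theta$. With the same identification as before, it therefore witnesses Definition 3.1 (b) for $\dot y$. Let $q$ be the induced system, and let $e_i\colon\mathbb B\to\mathbb B_q$ be the complete homomorphism $e_i(a)=[\![a\in\dot u^i\dot G]\!]$.

Given $a\ne0$, take $G\ni a$ and a guide $\bar F$ for $a$. We can force that $\theta$, $s^0$ and $s^1$ all obey $(F_{2j+1})_{j\in\omega}$. Then $u^0$ and $u^1$ obey $\bar F$, so $a\in u^0G\cap u^1G$. Thus $e_0(a)\wedge e_1(a)\ne0$. It follows that both $e_i$ are injective, so $q\le p_0,p_1$, and that $b\wedge\pi_1(b)\ne0$ in $\mathbb B_q$.

It suffices to verify the last assertion in the extension by $\mathbb C$. As $\xi\in R$, we have $d_\xi\in V[G]$. By the sparseness of $t$ over $V[G]$ and of $s$ over $V[G][t]$, almost every $l$ satisfies

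$$t_l\ge d_\xi(l)\qquad\text{and}\qquad\big|(s^0\cup s^1)\cap\big(\{\gamma_k\mid k\in K_{\le l}\}\times t_{l+1}\big)\big|\le l.$$

Fix such an $l$ and let $n\in[t_l,t_{l+1})$. For all but at most $l$ many $k\in K_l$,

$$(y_{\gamma_k}\triangle y_{\pi_1(\gamma_k)})\cap t_{l+1}=\{t_l\}.$$

For each of these $k$, the number $n$ is missing from one of $D^e(y_{\gamma_k})$ and $D^e(y_{\pi_1(\gamma_k)})$. There are at least $2l+1$ such $k$, so

$$n\notin E_l(\bar\gamma,e)\cap E_l(\pi_1\circ\bar\gamma,e).$$

Since $n\ge d_\xi(l)$, we conclude that $n\notin X(\bar\gamma,e,\xi)\cap X(\pi_1\circ\bar\gamma,e,\xi)$. $\square$

## 4. Models without P-Points

Let $\mathcal G\subseteq\mathbb Q$ be generic. In $V[\mathcal G]$, let $\mathbb A=\bigcup_{p\in\mathcal G}\mathbb B_p$ be the direct limit along the unique embeddings. Our model is $V[\mathcal G][G]$, where $G\subseteq\mathbb A$ is generic over $V[\mathcal G]$.

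Each $\mathbb B_p$ with $p\in\mathcal G$ is a regular subalgebra of $\mathbb A$. By Lemma 3.2 (1), the names $\dot x^p$ combine to a name for a set $x\subseteq\kappa\times\omega$. The pairs $(p,b)$ with $0\ne b\in\mathbb B_p$ are dense in $\mathbb Q*\dot{\mathbb A}$, and $(q,c)\le(p,b)$ whenever $q\le p$ and $c\le b$ in $\mathbb B_q$.

**Lemma 4.1.** *The following statements hold:*

(1) *$\mathbb Q$ is $\lambda^+$-cc and adds no new sequences of ground model elements of length less than $\lambda$.*

(2) *In $V[\mathcal G]$, the algebra $\mathbb A$ is ccc and complete. Hence $\mathbb Q*\dot{\mathbb A}$ preserves cofinalities.*

(3) *In $V[\mathcal G][G]$, the family $\{d_\xi\mid\xi<\lambda\}$ is dominating, $\operatorname{add}(\mathcal M)=\operatorname{cof}(\mathcal M)=\lambda$ and $\mathfrak c=\kappa$.*

*Proof.* (1) follows from Fact 3.4, Lemma 3.5 and Lemma 3.2 (2).

(2): Every $P\subseteq\mathcal G$ of size less than $\lambda$ has a lower bound in $\mathcal G$. Indeed, $P\in V$, and by Lemma 3.2 (2) some $q\in\mathcal G$ is, for each $p\in P$, either below $p$ or incompatible with it.

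So every subset of $\mathbb A$ of size less than $\lambda$ is a ground model subset of some $\mathbb B_p$ with $p\in\mathcal G$. As $\lambda>\omega_1$, the algebra $\mathbb A$ is ccc and $\sigma$-complete, hence complete.

(3): Consider fewer than $\lambda$ reals of $V[\mathcal G][G]$. By the previous paragraph, they lie in $V[G\cap\mathbb B_p]$ for some $p\in\mathcal G$. By Lemma 3.2 (1) and density, there is a $\xi<\lambda$ such that $d_\xi$ is dominating and $d_\xi\bmod2$ is Cohen over this model.

Therefore $\mathfrak b,\operatorname{cov}(\mathcal M)\ge\lambda$. It also follows that $\{d_\xi\mid\xi<\lambda\}$ is dominating and $\{d_\xi\bmod2\mid\xi<\lambda\}$ is non-meagre. Now use $\operatorname{add}(\mathcal M)=\min\{\mathfrak b,\operatorname{cov}(\mathcal M)\}$ and $\operatorname{cof}(\mathcal M)=\max\{\mathfrak d,\operatorname{non}(\mathcal M)\}$ (see [BJ95]).

Finally, the $x_\alpha$ are pairwise distinct, so $\mathfrak c\ge\kappa$. Since $\mathbb A$ is ccc and has $\kappa$ generators, $\mathfrak c\le\kappa^\omega=\kappa$. $\square$

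**Lemma 4.2.** *Suppose that $(p,b)$ forces that $\dot{\mathcal U}$ is a P-point, and let $\zeta<\lambda^+$. Then there are $(q,c)\le(p,b)$, an injective sequence $\bar\gamma$ in $S_q\cap[\zeta,\lambda^+)$, an $e\in2$ and a $\xi\in S_q\cap\lambda$ such that*

$$(q,c)\Vdash X(\bar\gamma,e,\xi)\in\dot{\mathcal U}.$$

*Proof.* For each $\gamma\in[\zeta,\lambda^+)$, choose $(p_\gamma,b_\gamma)\le(p,b)$ and $e_\gamma\in2$ such that $\gamma\in S_{p_\gamma}$ and

$$(p_\gamma,b_\gamma)\Vdash D^{e_\gamma}(x_\gamma)\in\dot{\mathcal U}.$$

By Fact 3.4 there are distinct ordinals $\gamma_k$ for $k\in\omega$ such that the $p_{\gamma_k}$ are twins, $\pi_k(b_{\gamma_0})=b_{\gamma_k}$, and all $e_{\gamma_k}$ have the same value $e$. Lemma 3.5 yields a common extension $q'$ and an element $c'\le b_{\gamma_0}$. In particular $(q',c')\le(p,b)$.

Consider a generic filter containing $(q',c')$. For every $l$, it contains $(p_{\gamma_k},b_{\gamma_k})$ for all but at most $l$ many $k\in K_l$. The intersection of the corresponding sets $D^e(x_{\gamma_k})$ belongs to $\mathcal U$ and is contained in $E_l(\bar\gamma,e)$. Hence $E_l(\bar\gamma,e)\in\mathcal U$ for all $l$.

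As $\mathcal U$ is a P-point, there are $Y\in\mathcal U$ and $h\in\omega^\omega$ with $Y\setminus h(l)\subseteq E_l(\bar\gamma,e)$ for all $l$. By Lemma 4.1 (3), $h\le^*d_\xi$ for some $\xi<\lambda$. Then $Y\subseteq^*X(\bar\gamma,e,\xi)$, so $X(\bar\gamma,e,\xi)\in\mathcal U$. Choose $(q,c)\le(q',c')$ forcing this for a particular $\xi$, with $\xi\in S_q$. $\square$

Combining this lemma with the second amalgamation lemma, we arrive at our main result.

**Theorem 4.3.** *Let $\lambda$ be a regular uncountable cardinal such that $\lambda^{<\lambda}=\lambda$ and $\mu^\omega<\lambda$ for all $\mu<\lambda$, and let $\kappa=\kappa^\omega>\lambda$. Then $\mathbb Q*\dot{\mathbb A}$ preserves cofinalities and forces that there are no P-points and*

$$\operatorname{add}(\mathcal M)=\mathfrak b=\mathfrak d=\operatorname{cof}(\mathcal M)=\lambda<\mathfrak c=\kappa.$$

*Proof.* By Lemma 4.1, only the statement about P-points remains. Suppose that $(p,b)$ forces that $\dot{\mathcal U}$ is a P-point. For each $\zeta<\lambda^+$, let $(q_\zeta,c_\zeta)$, $\bar\gamma^\zeta$, $e_\zeta$ and $\xi_\zeta$ be given by Lemma 4.2.

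For $\lambda^+$ many $\zeta$, the pair $(e_\zeta,\xi_\zeta)$ has the same value $(e,\xi)$. Apply Fact 3.4 to these $q_\zeta$, marked with $c_\zeta$ and $\bar\gamma^\zeta$, and let $R$ be the root. Then $\xi\in R$, and $R\cap\lambda^+$ is bounded in $\lambda^+$.

Choose two of the remaining indices, $\zeta$ and $\eta$, above $R\cap\lambda^+$. Then $q_\zeta$ and $q_\eta$ are twins, $\bar\gamma^\zeta$ avoids $R$, and the witnessing map sends $\bar\gamma^\zeta$ to $\bar\gamma^\eta$ and $c_\zeta$ to $c_\eta$. Let $q$ be given by Lemma 3.6.

The condition $(q,c_\zeta\wedge c_\eta)$ forces that $X(\bar\gamma^\zeta,e,\xi)$ and $X(\bar\gamma^\eta,e,\xi)$ both belong to $\dot{\mathcal U}$ and have finite intersection. This is impossible, as $\dot{\mathcal U}$ is forced to be non-principal. $\square$

Under GCH, the assumptions on $\lambda$ hold for every $\lambda=\mu^{++}$ with $\mu$ infinite. Take $\lambda=\omega_2$ and $\kappa=\omega_3$. Since $\mathbb Q$ preserves CH, we obtain the following:

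**Corollary 4.4.** *If ZFC is consistent, then there is a model of CH with a ccc extension in which $\mathfrak b=\mathfrak d=\omega_2$, $\mathfrak c=\omega_3$ and there are no P-points.*

## 5. Further Cardinal Characteristics

We finish by computing the remaining entries of Cichoń's diagram in the model of Theorem 4.3. Fix $\varepsilon\in(0,1/2)$. A set $Z$ *$\varepsilon$-almost bisects* an infinite $Y\subseteq\omega$ if

$$\frac12-\varepsilon<\frac{|Z\cap Y\cap n|}{|Y\cap n|}<\frac12+\varepsilon$$

for almost all $n$. The associated reaping and splitting numbers satisfy $\operatorname{cov}(\mathcal N)\le\mathfrak r_{1/2\pm\varepsilon}$ and $\mathfrak s_{1/2\pm\varepsilon}\le\operatorname{non}(\mathcal N)$ (see [FKL23, Theorems 2.3 and 3.4]). The block argument of [FKL23, Lemma 4.1] shows that both strict inequalities obtained in that paper hold in our model.

**Theorem 5.1.** *In the model of Theorem 4.3,*

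$$\omega_1=\mathfrak s=\operatorname{cov}(\mathcal N)=\mathfrak r_{1/2\pm\varepsilon}<\operatorname{add}(\mathcal M)=\operatorname{cof}(\mathcal M)<\mathfrak s_{1/2\pm\varepsilon}=\operatorname{non}(\mathcal N)=\mathfrak c.$$

*Proof.* Fix an interval partition $(I_n)$ with $|I_n|>2^n|I_{<n}|$. Partition $\omega$ into finite sets $M_n$, and choose bijections $m\mapsto a_m$ from $M_n$ onto $\mathcal P(I_n)$. For $\alpha<\kappa$, define $Y_\alpha$ by letting $Y_\alpha\cap I_n$ be the symmetric difference of the sets $a_m$ with $m\in x_\alpha\cap M_n$. Changing a single bit of $x_\alpha$ in $M_n$ can then turn $Y_\alpha\cap I_n$ into any prescribed subset of $I_n$.

The actions on the algebras $\mathbb B_p$ combine to a continuous action of $\Gamma(\kappa\times\omega)$ on $\mathbb A$. In particular, each $Y_\alpha$ is infinite, by the argument given for $x_\alpha$ in section 3.

Let $Z=\dot Z^G\in[\omega]^\omega$. For each $n$, only finitely many single bit changes affect the truth value of "$n\in\dot Z$". So for all but countably many $\alpha$, no single bit change in $x_\alpha$ affects $Z$. Fix such an $\alpha$.

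Suppose that the inequalities defining $\varepsilon$-almost bisection hold for $Z$ and $Y_\alpha$ from $n_0$ on. By continuity, they still do after any sufficiently late single bit change in $x_\alpha$. For large $n$, use such a change to make $Y_\alpha\cap I_n$ the larger of $I_n\cap Z$ and $I_n\setminus Z$. The ratio at the end of $I_n$ is then within $2^{1-n}$ of $0$ or $1$, a contradiction.

Thus each $Z$ can $\varepsilon$-almost bisect $Y_\alpha$ for only countably many $\alpha$. This gives $\mathfrak r_{1/2\pm\varepsilon}=\omega_1$ and $\mathfrak s_{1/2\pm\varepsilon}=\kappa$.

Similarly, for $\alpha$ as above, a statement $Z\setminus n_0\subseteq D^e(x_\alpha)$ would be destroyed by every single bit change in $x_\alpha$, so it is false. Hence $\{D^0(x_\alpha)\mid\alpha<\omega_1\}$ is a splitting family. $\square$

In particular, Martin's axiom for $\omega_1$ dense sets fails in our models.

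**Question C.** *Does $\mathfrak p>\omega_1$, or at least $\mathrm{MA}_{\omega_1}$, imply that there is a P-point?*

Our models contain Q-points because they satisfy $\operatorname{cov}(\mathcal M)=\mathfrak d$. The next step towards Question A is therefore the following:

**Question D.** *Is it consistent that $\operatorname{cov}(\mathcal M)<\mathfrak d$ and there are no P-points?*
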